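\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\PSL}{{\rm PSL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cE}{{\cal E}}

\begin{document}

\title{Regular maps \\ on almost all non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost all compact non-orientable surfaces carry a regular map, and we count the exceptions. The number of $g\le X$ for which the non-orientable surface of genus $g$ carries no regular map is asymptotic to $\kappa X/\sqrt{\log\log X}$, where $\kappa$ is a positive constant.

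\vskip 3mm

\noindent {\em Keywords:} Regular map; Non-orientable surface; Genus spectrum; Linear fractional group; Divisors in residue classes.
\end{abstract}

%------------------------------------------------
\section{Introduction}

A map on a compact surface is {\em regular} if its automorphism group is transitive on flags. All vertices of such a map have a common valency $k$ and all faces a common length $\ell$, and the pair $(k,\ell)$ is the {\em type} of the map. The automorphism group $G$ is generated by the reflections $a,b,c$ in the sides of one flag. They may be labelled so that $\langle b,c\rangle$, $\langle a,c\rangle$ and $\langle a,b\rangle$ stabilise a vertex, an edge and a face, and have orders $2k$, $4$ and $2\ell$. The surface is non-orientable exactly when the rotations $ab$ and $bc$ already generate $G$, and its genus $g$ is then given by
\[ g-2=|G|\left(\frac14-\frac1{2k}-\frac1{2\ell}\right). \]
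Conversely, any finite group with such generators yields a regular map. We refer to \cite{BS} for this correspondence and to \cite{Sir} for a survey.
\smallskip

Regular maps are usually classified by their graph, their surface or their group. The starting point of this paper is work of the third kind by Erskine, Hri\v{n}\'akov\'a and \v{S}ir\'a\v{n} \cite{EHS}, who enumerated the orientably-regular maps on the twisted linear fractional groups; see \cite{Sah,CPS2} for $\PSL(2,q)$ and $\PGL(2,q)$, and \cite{Fe+} for a recent continuation. One of the main uses of information about groups is to decide what happens on a given surface, and there the first question is whether the surface carries a regular map at all.
\smallskip

Every orientable surface does. Among non-orientable surfaces there are exceptions, beginning with those of genus $2$, $3$, $18$, $24$ and $27$. Let us call $g$ a {\em gap} if the non-orientable surface of genus $g$ carries no regular map. The principal results about gaps are the following.
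\begin{itemize}
\item Conder and Everitt \cite{CE} constructed regular maps whose genera fill several arithmetic progressions, covering more than $77$ per cent of all positive integers.
\item Breda d'Azevedo, Nedela and \v{S}ir\'a\v{n} \cite{BNS} proved that there are infinitely many gaps: $p+2$ is a gap for every prime $p\equiv 1$ mod $12$ other than $13$.
\item Their classification of maps of Euler characteristic $-p$ has been followed by classifications for $-p^2$ \cite{CPS} and $-3p$ \cite{CNS}, both of which give more gaps, and recently for $-p^4$ and for minus a product of two primes \cite{LT1,LT2}.
\end{itemize}
The classifications just listed concern $O(X\log\log X/\log X)$ of the genera up to $X$, while the progressions leave a positive proportion uncovered. As far as we know, it has remained open whether the gaps have density zero.
\smallskip

We show that they do, and we find an asymptotic formula for their number. There are far more gaps than the known families supply, and their proportion tends to zero very slowly. The reason is a threshold. Almost every gap has $g-2\equiv 1$ mod $4$. For such $g$, a prime factor $p\equiv 3$ mod $4$ of $g-2$, with $p>3$, almost always produces a regular map if $p$ is smaller than about $(\log g)^{\log 2}$, and almost never helps if it is larger.
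\smallskip

Section \ref{sec:pre} collects facts about Sylow subgroups, and section \ref{sec:fam} constructs the maps that cover almost all genera. In sections \ref{sec:comp} and \ref{sec:lin} we analyse arbitrary regular maps of odd Euler characteristic. As in \cite{BNS}, this rests on the Gorenstein--Walter theorem; the full classification of finite simple groups is not needed. Sections \ref{sec:below} and \ref{sec:above} establish the two sides of the threshold. In section \ref{sec:enum} we put these together and obtain the following.
\bigskip

\noindent {\bf Theorem} {\sl There is a constant $\kappa>0$ such that the number of $g\le X$ for which the non-orientable surface of genus $g$ carries no regular map is
\[ (\kappa+o(1))\,\frac{X}{\sqrt{\log\log X}}\qquad {\rm as}\ X\to\infty . \]
In particular, the genera of the non-orientable regular maps have density $1$.}
\bigskip

\noindent In section \ref{sec:types} we show that almost every non-orientable surface carries regular maps of at least $(\log g)^{\log 2-o(1)}$ different types, and that this exponent is exact for odd $g$. Section \ref{sec:rem} has some closing remarks.

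%------------------------------------------------
\section{Triples and their Sylow subgroups}\label{sec:pre}

All logarithms are natural, and $m_p$ denotes the largest power of the prime $p$ dividing $m$. An integer is {\em squarefull} if no prime divides it exactly once; there are $O(\sqrt X)$ squarefull integers up to $X$. The four-group counts as dihedral. Throughout, $\cP$ is the set of primes $p\equiv 3$ mod $4$ with $p>3$.
\smallskip

By a {\em triple} we mean a finite group $G$ together with involutions $a,b,c$ such that $ac$ is an involution and $G=\langle ab,bc\rangle$. If $a,b,c$ generate $G$, the last condition says that no homomorphism $G\to\{\pm1\}$ sends all of them to $-1$. Since $G$ is not cyclic, $b$ differs from $a$ and $c$. We write $k$ and $\ell$ for the orders of $bc$ and $ab$, and put
\[ V=\frac{|G|}{2k}\ ,\qquad E=\frac{|G|}{4}\ ,\qquad F=\frac{|G|}{2\ell}\ ,\qquad N=E-V-F\ . \]
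We say that the triple {\em realises} $N$. For $N>0$, the number $g=N+2$ is thus a gap if and only if no triple realises $N$. Interchanging $a$ and $c$ gives the {\em dual} triple, which has type $(\ell,k)$ and realises the same $N$. Our first lemma is well known, cf. \cite{BNS,CPS}.

\begin{lem}\label{l:syl}
Let a triple with group $G$ realise $N>0$. Then:
\begin{itemize}
\item[{\rm (a)}] $k,\ell\ge 3$ and $|G|\le 84N$;
\item[{\rm (b)}] for every odd prime $p$, the integer $|G|_p/\max\{k_p,\ell_p\}$ divides $N$;
\item[{\rm (c)}] if $N$ is odd, the Sylow $2$-subgroups of $G$ are dihedral.
\end{itemize}
\end{lem}

\begin{proof}
The number $1/2-1/k-1/\ell$ is positive and hence at least $1/42$, giving (a). The integer in (b) divides each of $V$, $E$ and $F$. If $N$ is odd then so is one of $V,E,F$, and one of the dihedral groups $\langle b,c\rangle$, $\langle a,c\rangle$, $\langle a,b\rangle$ contains a Sylow $2$-subgroup. This is not cyclic, because $G$ contains the four-group $\langle a,c\rangle$.
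\end{proof}

\begin{lem}\label{l:dih}
Let $G$ be the group of a triple.
\begin{itemize}
\item[{\rm (a)}] In a dihedral quotient of $G$ of order $2m$, with $m>1$ odd, either $a=1$ and $bc$ has order $m$, or $c=1$ and $ab$ has order $m$. For given $m$, each alternative holds for at most one quotient.
\item[{\rm (b)}] If $p$ is odd and $G$ is $p$-solvable with a non-trivial cyclic Sylow $p$-subgroup $P$, then $G/O_{p'}(G)$ is dihedral of order $2|P|$. In particular, $|P|$ divides $k$ or $\ell$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The quotient has no four-subgroup, so one of $a$, $c$, $ac$ is trivial in it. If $ac$ were trivial, then $ab$ and $bc$ would generate a cyclic group. If $a$ is trivial, then $b$ and $c$ generate the quotient, $bc$ has order $m$ there, and the kernel is the normal closure of $a$ and $(bc)^m$. The case of $c$ is dual.

(b) The largest normal $p$-subgroup of $G/O_{p'}(G)$ contains its own centraliser \cite[Section 6.3]{Gor}, so it is the whole image of $P$. The quotient by it embeds in the cyclic group $\Aut(P)$. As $G$ is generated by involutions, that quotient has order exactly $2$, and it acts by inversion.
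\end{proof}

Suppose that the group $G$ of a triple has dihedral Sylow $2$-subgroups, and let $O$ be its largest normal subgroup of odd order. Then $O$ is solvable \cite{FT}. The Gorenstein--Walter theorem \cite{GW} says that $G/O$ is a dihedral $2$-group, or is $A_7$, or has a normal subgroup of odd index isomorphic to $\PSL(2,q)$ or $\PGL(2,q)$ with $q$ odd. Since $G$ is generated by involutions, this odd index is $1$. For the same reason $G/G'$ is a $2$-group, and so $O\le G'$. We therefore have two cases:
\begin{itemize}
\item[(I)] $O$ is a normal $2$-complement, and $G$ is solvable;
\item[(II)] $G/O$ is $\PSL(2,q)$, $\PGL(2,q)$ or $A_7$, and $|G:G'|\le 2$.
\end{itemize}

%------------------------------------------------
\section{A three-parameter family of maps}\label{sec:fam}

For $j=t=1$ the maps below are the Petrie duals of the toroidal maps $\{3,6\}_{(n,0)}$. The parameters $j$ and $t$ each add a cyclic normal subgroup in the manner of \cite{CE}, and for $n=1$ one obtains products of two dihedral groups, as in \cite{BNS}. What matters for us is that both cyclic parameters are available for every $n$.

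\begin{prop}\label{p:fam}
Let $n,j,t$ be positive integers, with $j$ and $t$ odd and $\gcd(n,t)=1$. Then there is a triple of type $(6j,2nt)$ realising
\begin{equation}\label{e:fam} N=n\big((3j-1)(nt-1)-1\big)\ . \end{equation}
\end{prop}

\begin{proof}
Let $\zeta=e^{\pi i/3}$ and let $U$ be the additive group $\Z[\zeta]/(n)\times \Z/(t)$. Let $D=\langle b,c\rangle$ be dihedral, with $bc$ of order $6j$, acting on $U$ by
\[ b(x,y)=(\zeta\overline x,\,-y)\ ,\qquad c(x,y)=(\overline x,\,y)\ . \]
Then $bc(x,y)=(\zeta x,-y)$. As $j$ is odd, the central involution $z=(bc)^{3j}$ of $D$ acts on $U$ as $-1$. In $G=U\rtimes D$ put $a=wz$, where $w=(1,1)\in U$. The element $a$ is an involution different from $c$, and it commutes with $c$ because $c$ fixes $w$.

The group $\langle a,b,c\rangle$ contains $D$ and $w$. Since $\gcd(n,t)=1$, the $D$-images of $w$ generate $U$, and so $\langle a,b,c\rangle=G$. The image $zb$ of $ab$ in $D$ is an involution, and $(ab)^2$ is the element $w+zb(w)=(1-\zeta,2)$ of $U$. This has order $nt$, because $1-\zeta$ is a unit and $t$ is odd. Hence $ab$ has order $2nt$.

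For the same two reasons, the map $u\mapsto u-bc(u)$ is a bijection of $U$, so that $U\le G'$. A homomorphism $G\to\{\pm1\}$ sending $b$ and $c$ to $-1$ therefore sends both $w$ and $z$, and hence $a$, to $1$. Thus we have a triple. Its group has order $12jn^2t$, which gives $E=3jn^2t$, $V=n^2t$ and $F=3jn$, and (\ref{e:fam}) follows.
\end{proof}

The choice $n=j=1$ gives $N=2t-3$, and the choice $n=3$, $t=1$ gives $N=18j-9$. This recovers two known progressions.

\begin{cor}\label{c:easy}
Every positive $N$ with $N\equiv 3$ mod $4$ or $N\equiv 9$ mod $36$ is realised. \hfill $\Box$
\end{cor}

%------------------------------------------------
\section{Odd characteristic: Groups with a normal $2$-complement}\label{sec:comp}

We now show that every triple in case (I) obeys an equation of the same shape as (\ref{e:fam}). For a positive integer $\rho$, let $\rho^\flat$ be the product of the primes dividing $\rho$ exactly once. A {\em representation} of $N>0$ is a choice of integers $\rho\ge1$ and $K,L\ge 2$ such that
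\[ N=\rho\big((K-1)(L-1)-1\big)\qquad {\rm and}\qquad \rho^\flat\mid KL\ . \]

Throughout this section we consider a triple in case (I) realising an odd $N>0$, and we write $S=G/O$. The images of $a,b,c,ac$ in $S$ are involutions, and the images of $ab$ and $bc$ generate $S$.

If $|S|=4$, it follows that $b=ac$ in $S$. If $|S|\ge8$, then the four-group $\langle a,c\rangle$ contains the central involution of $S$, which lies in $S'=\Phi(S)$. This involution is not $ac=ab\cdot bc$, since otherwise $S/\Phi(S)$ would be cyclic. After passing to the dual triple if necessary, we may assume that it is $a$. Thus
\begin{equation}\label{e:a} a\in G'\qquad {\rm if}\ |S|\ge 8\ . \end{equation}
In both cases $\langle b,c\rangle$ maps onto $S$, and $k_2=|S|/2$, $\ell_2=2$. We put
\[ K=k/2\ ,\qquad L=\ell/2\ ,\qquad \rho=E/(KL)\ . \]

\begin{prop}\label{p:rep}
The numbers $\rho,K,L$ form a representation of $N$.
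\end{prop}

\begin{proof}
We have $V=E/K$ and $F=E/L$, so $N=\rho(KL-K-L)$. Also $K,L\ge 2$ by Lemma \ref{l:syl}(a). The numbers $E$ and $KL$ have the same $2$-part. To see that $\rho$ is an integer, it therefore suffices to prove that $k_p\ell_p\le|G|_p$ for each odd prime $p$ dividing both $k$ and $\ell$.

Consider any subgroup $Z$ of order $p$ whose normaliser maps onto $S$. Compose the action of the normaliser on $Z$ with the projection of $\Aut(Z)=(\Z/(p))^*$ onto its Sylow $2$-subgroup. The result is trivial on elements of odd order, so it defines a homomorphism on $S$, and hence a homomorphism $\psi_Z$ on $G$. Conjugate subgroups $Z$ give the same $\psi_Z$.

This applies to the subgroup $Z$ of order $p$ in $\langle bc\rangle$, for which $\psi_Z(b)=\psi_Z(c)=-1$. If $Z$ were conjugate to the subgroup of order $p$ in $\langle ab\rangle$, we would also have $\psi_Z(a)=-1$, which is impossible in a triple. So when the Sylow $p$-subgroups of $\langle bc\rangle$ and $\langle ab\rangle$ are conjugated into one Sylow $p$-subgroup of $G$, they meet trivially. This proves that $k_p\ell_p\le |G|_p$.

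Finally, suppose that a prime $p$ divides $\rho^\flat$ but not $KL$. Then $p$ is odd and $|G|_p=p$. By Lemma \ref{l:dih}(b), $p$ divides $k$ or $\ell$, a contradiction.
\end{proof}

The next result is the obstruction responsible for almost all gaps.

\begin{prop}\label{p:obs}
Suppose that $N\equiv 1$ mod $4$, and that $N$ is not divisible by the square of any prime congruent to $3$ mod $4$. Then $\rho$ has a prime factor in $\cP$.
\end{prop}

\begin{proof}
Let $p\equiv 3$ mod $4$ be a prime and let $P$ be a Sylow $p$-subgroup of $G$. We first describe what happens if $P$ is not cyclic. By Lemma \ref{l:syl}(b) we then have
\begin{equation}\label{e:P} |P|=p\cdot\max\{k_p,\ell_p\}\ . \end{equation}
So $P$ has a cyclic subgroup of index $p$, and all its subgroups are $2$-generated. Let $\overline G=G/O_{p'}(G)$ and $R=O_p(\overline G)$. The group $H=\overline G/R$ acts faithfully on $W=R/\Phi(R)$ \cite[Section 6.3]{Gor}, a vector space of dimension at most $2$, and $O_p(H)=1$. If $p$ divided $|H|$, then $H$ would contain two Sylow $p$-subgroups of $\GL(2,p)$, and hence $\SL(2,p)$. This is impossible, since the quaternion group is not a section of $S$. Therefore $H$ is a $p'$-group, $R\cong P$, $\dim W=2$, and $\overline G/\Phi(R)\cong W\rtimes H$.
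\smallskip

Assume that $|S|\ge 8$. We claim that $V_p$ is $1$ or $p^2$ for every prime $p\equiv3$ mod $4$. If $P$ is cyclic, then Lemma \ref{l:dih} and (\ref{e:a}) show that $|P|$ divides $k$, so $V_p=1$.

Let $P$ be non-cyclic. If $H$ were abelian, then by (\ref{e:a}) the image of $a$ in $W\rtimes H$ would lie in $W$ and so be trivial. Then $W\rtimes H$ would be generated by $b$ and $c$ and so be dihedral, which it is not. Hence $H$ is non-abelian, and $W$ is irreducible by Maschke's theorem. If $|P|\ge p^3$, the elements of order at most $|P|/p^2$ form a characteristic subgroup of index $p$ in $P$ (see \cite[Section 5.4]{Gor} for the two possible groups), contrary to irreducibility. Thus $|P|=p^2$ and $\overline G\cong W\rtimes H$. By (\ref{e:a}), $a$ has determinant $1$ on $W$ and so acts as $\pm1$. It follows that $b$ and $c$ act as non-commuting involutions, each of determinant $-1$. Then $bc$ acts as a non-trivial $p'$-element of determinant $1$, and fixes no non-zero vector. Its order in $\overline G$ is therefore prime to $p$. So $p\nmid k$ and $V_p=p^2$, as claimed.

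Since $V$ is odd, the claim gives $V\equiv 1$ mod $4$. But $F$ is even and $L$ is odd, so $E-F=F(L-1)$ is divisible by $4$. Hence $N\equiv 3$ mod $4$, contrary to our hypothesis.
\smallskip

We conclude that $|S|=4$. Now $K$ and $L$ are odd, so $N\equiv-\rho$ mod $4$ and $\rho\equiv 3$ mod $4$. It remains to show that $3\nmid\rho$, that is, $|P|\le k_3\ell_3$ for $p=3$. For cyclic $P$ this follows from Lemma \ref{l:dih}(b). Otherwise $H$ is a $3'$-subgroup of $\GL(2,3)$, hence a $2$-group and a quotient of the four-group $S$. So $W$ is a direct sum of two invariant lines. Factoring out one line, together with the centraliser in $H$ of the other, gives a quotient of $G$ which must be dihedral of order $6$, as it is generated by involutions. The two quotients obtained in this way are distinct. By Lemma \ref{l:dih}(a), $3$ divides both $k$ and $\ell$, and (\ref{e:P}) gives $|P|\le k_3\ell_3$.
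\end{proof}

%------------------------------------------------
\section{Odd characteristic: The linear fractional case}\label{sec:lin}

We turn to case (II). There is no need to list these maps. It will be enough to know that, up to a negligible set, the numbers they realise form a union of periodic sets whose densities have a rapidly convergent sum.
\smallskip

Call a triple {\em reduced} if its group has dihedral Sylow $2$-subgroups, falls under case (II) and has no non-trivial normal cyclic Sylow subgroup, and if $\ell\ge3$. We do not require $N>0$ here. The {\em parameters} of a reduced triple are $(h,k,\ell)$, where $h=|G|$. We put $A=E-F$ and $B=V$. These integers depend only on the parameters, and $h/12\le A<h$.

A reduced triple is {\em extendable} if there is a homomorphism $\psi:G\to\{\pm1\}$ with $\psi(a)=1$ and $\psi(b)=\psi(c)=-1$. In this case we call
\[ \{\,tA-B;\ t\in\Z,\ \gcd(t,h)=1\,\} \]
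the {\em linear family} with parameters $(h,k,\ell)$. It is a union of residue classes mod $Ah$, and it lies in one residue class mod $A$. Part (a) of the next result is the construction of \cite{CE}.

\begin{prop}\label{p:lin}
{\rm (a)} Every positive member $N=tA-B$ of a linear family is realised, and satisfies $0<th\le 84N$.

{\rm (b)} Let a triple in case {\rm (II)} realise an odd $N>0$, and suppose that it is not reduced. Then $N=tA-B$ is a member of a linear family with some parameters $(h,k_0,\ell_0)$, and the triple or its dual has type $(tk_0,\ell_0)$.
\end{prop}

\begin{proof}
(a) Clearly $t>0$. Let $G_0$ be the group of the extendable triple, of type $(k_0,\ell_0)$, and let it act on a cyclic group $\langle w\rangle$ of order $t$ through $\psi$. In $\langle w\rangle\rtimes G_0$ consider the involutions $a$, $wb$ and $c$. The element $wbc$ has order $tk_0$, since $\psi(bc)=1$. The element $awb$ has order $\ell_0$, since $\psi(ab)=-1$. Together they generate $\langle w\rangle\rtimes G_0$. We obtain a triple realising $tA-B$, and Lemma \ref{l:syl}(a) gives $th\le 84N$.
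\smallskip

(b) Let $C$ be the product of all normal cyclic Sylow subgroups of $G$. It is cyclic, of odd order $t>1$ coprime to the order $h$ of $G_0=G/C$. For each prime $p\mid t$, Lemma \ref{l:dih} shows that $G/O_{p'}(G)$ is dihedral of order $2t_p$. This yields a homomorphism $\psi:G\to\{\pm1\}$ taking $(a,b,c)$ to $(1,-1,-1)$ or to $(-1,-1,1)$. As $|G:G'|\le 2$, the homomorphism is the same for all $p\mid t$. After passing to the dual we may assume that it is the first one.

The images of $a,b,c$ in $G_0$ form a triple in case (II), of type $(k_0,\ell_0)$ say. Since $\psi$ factors through $G_0$, the number $\ell_0$ is even. The group $G$ embeds in the direct product of $G_0$ and the groups $G/O_{p'}(G)$ for $p\mid t$. In the latter groups $bc$ has order $t_p$ and $ab$ has order $2$. Hence $k=tk_0$ and $\ell=\ell_0\ge 3$, and consequently $N=tA-B$.

It remains to see that $G_0$ has no non-trivial normal cyclic Sylow subgroup. Such a subgroup would be $PC/C$ for a cyclic Sylow subgroup $P$ of $G$, of odd order prime to $t$. As $G$ acts on $C$ through $\psi$, we would have $PC=P\times C$. Then $P$ would be normal in $G$, contrary to the definition of $C$.
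\end{proof}

The orders of reduced triples are sparse because they have large squarefull parts or large linear fractional quotients. Larsen \cite{Lar} used a related principle to count the orders of Hurwitz groups.

\begin{prop}\label{p:sparse}
The sum of $h^{-9/10}$ over all distinct parameters $(h,k,\ell)$ of reduced triples is finite.
\end{prop}

\begin{proof}
Let $G$ be the group of a reduced triple and let $r=|G/O|$. Let $m$ be the product of the primes which divide $h$ exactly once and do not divide $r$. Write $|O|=um$, so that $h=rum$. Every prime factor of $u$ divides $r$ or divides $u$ at least twice. Thus $u$ is the product of a divisor of $r$ and a squarefull number.

Let $J$ be the Fitting subgroup of $O$. No prime factor of $m$ divides $|J|$, for otherwise $G$ would have a normal Sylow subgroup of prime order. So $m$ divides $|O:J|$ and $|J|$ divides $u$. By a theorem of Gasch\"utz, $O/J$ acts faithfully and completely reducibly on $J/\Phi(O)$. By the P\'alfy--Wolf theorem, a solvable group acting in this way on a module $M$, possibly of mixed characteristic, has order at most $|M|^{9/4}$. Both results can be found in \cite[Sections 1 and 3]{MW}. Hence $m\le u^3$.

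Summing over the distinct values of $h$, we obtain
\[ \sum_h h^{-8/9}\ \le\ \sum_{r,u}(ru)^{-8/9}\sum_{m\le u^3}m^{-8/9}\ \ll\ \sum_{r,u}r^{-8/9}u^{-5/9}\ \le\ \sum_r d(r)\,r^{-8/9}\sum_{v\ {\rm squarefull}}v^{-5/9}\ , \]
where $d$ is the divisor function. Both sums on the right converge, as $r$ is $2520$, $q(q^2-1)/2$ or $q(q^2-1)$. Finally, $k$ and $\ell$ divide $h$, so each $h$ occurs in at most $d(h)^2\ll h^{1/90}$ sets of parameters.
\end{proof}

%------------------------------------------------
\section{Divisors in residue classes: Below the threshold}\label{sec:below}

To solve (\ref{e:fam}) for given $N$ and $n$, we need a divisor of $N/n+1$ in prescribed residue classes. Erd\H{o}s \cite{Erd} proved that almost all integers up to $Y$ have a divisor in every reduced residue class to a given modulus smaller than $(\log Y)^{\log 2-\eta}$; see also \cite{EH}. We need a variant with an error term and with a set of classes as the target. The proof uses the second moment method of Erd\H{o}s and R\'enyi \cite{ER}.

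The standard estimates quoted by name in this section and the next can be found in \cite{Ten}. From now on $\varepsilon$ denotes a positive constant, not always the same. Both $\varepsilon$ and the implied constants may depend on the parameters $\eta$ and $\theta$.

\begin{lem}\label{l:erd}
Fix $\eta$ with $0<\eta<1/4$, and let $\lambda=\log Y$. Let $Q\le\lambda^2$, and let $T$ be a set of reduced residue classes mod $Q$ whose density $\tau=|T|/\varphi(Q)$ is at least $\lambda^{\eta-\log2}$. Then all but $O(Y\lambda^{-\varepsilon})$ positive integers $M\le Y$ have at least $\tau\lambda^{\log2-\eta}$ divisors lying in $T$.
\end{lem}

\begin{proof}
Let $Y$ be large. Put $\theta=\eta/4$, $y=\exp(\lambda^\theta)$ and $w=(1-2\theta)\log\lambda$, so that $y>Q$ and $2^w\ge\lambda^{\log2-\eta/2}$. For a positive integer $m$, let $\omega(m)$ be the number of distinct primes $p>y$ dividing $m$, and let $\Delta(m)$ be the set of the $2^{\omega(m)}$ squarefree products of these primes. For a Dirichlet character $\chi$ mod $Q$ put
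\[ f_\chi(m)=\sum_{d\in\Delta(m)}\chi(d)=\prod_{p\mid m,\ p>y}(1+\chi(p))\ ,\qquad \widehat T(\chi)=\sum_{x\in T}\overline{\chi(x)}\ . \]
For a reduced class $x$, the number of $d\in\Delta(m)$ with $dx\in T$ is
\[ R_m(x)=\frac1{\varphi(Q)}\sum_\chi \widehat T(\chi)f_\chi(m)\chi(x)\ . \]
Call $x$ {\em bad} for $m$ if $R_m(x)<\tau\lambda^{\log2-\eta}$, and let $\beta(m)$ be the proportion of reduced classes that are bad. We claim that
\begin{equation}\label{e:beta} \sum_{m\le Y}\frac{\beta(m)}m\ \ll\ \lambda^{1-\varepsilon}\ . \end{equation}

If $f(m)=\prod_{p\mid m}f(p)$ with $0\le f(p)\le2$, then comparison with an Euler product gives
\begin{equation}\label{e:euler} \sum_{m\le Y}\frac{f(m)}m\ \ll\ \exp\Big(\sum_{p\le Y}\frac{f(p)}p\Big)\ . \end{equation}
First take $f(m)=s^{\omega(m)}$ with $s=(1-2\theta)/(1-\theta)<1$. By Mertens' theorem, the terms of (\ref{e:beta}) with $\omega(m)<w$ contribute
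\[ \ll\ s^{-w}\lambda^{\theta+s(1-\theta)}\ =\ \lambda^{1-\theta+(1-2\theta)\log(1/s)}\ . \]
The exponent is smaller than $1$, because $\log(1/s)<\theta/(1-2\theta)$.

Now let $\omega(m)\ge w$. The mean of $R_m$ is $\tau2^{\omega(m)}$, and at a bad class $R_m$ is less than half of this. By Chebyshev's inequality and the orthogonality of characters,
\[ \beta(m)\ \le\ \frac4{|T|^2}\sum_{\chi\ne\chi_0}|\widehat T(\chi)|^2\,\frac{|f_\chi(m)|^2}{4^{\omega(m)}}\ \le\ \frac{4\cdot2^{-w}}{|T|^2}\sum_{\chi\ne\chi_0}|\widehat T(\chi)|^2\,\frac{|f_\chi(m)|^2}{2^{\omega(m)}}\ . \]
Apply (\ref{e:euler}) to $f(m)=|f_\chi(m)|^2/2^{\omega(m)}$. Here $f(p)=1$ for $p\le y$, and $f(p)=1+{\rm Re}\,\chi(p)$ for $p>y$. Since $Q\le(\log y)^{2/\theta}$, the Siegel--Walfisz theorem gives $\sum_{y<p\le Y}\chi(p)/p=O(1)$ for $\chi\ne\chi_0$. Hence $\sum_{m\le Y}f(m)/m\ll\lambda$. As $\sum_\chi|\widehat T(\chi)|^2=\varphi(Q)|T|$, the terms of (\ref{e:beta}) with $\omega(m)\ge w$ contribute $\ll 2^{-w}\lambda/\tau\le\lambda^{1-\eta/2}$. This proves (\ref{e:beta}).
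\smallskip

Let $u=2\log\lambda$. The number of $M\le Y$ with no prime factor greater than $Y^{1/u}$ is $\ll Ye^{-u/2}=Y/\lambda$, by \cite[Chapter III.5]{Ten}. Any other $M\le Y$ has the form $mp$ with $p>Y^{1/u}$ prime, and it has at least $R_m(p)$ divisors in $T$. It can therefore be exceptional only if the class of $p$ is bad for $m$. For a fixed $m\le Y^{1-1/u}$, the Brun--Titchmarsh inequality shows that there are $\ll\beta(m)uY/(m\lambda)$ primes $p\le Y/m$ in bad classes. Summing over $m$ and using (\ref{e:beta}) completes the proof.
\end{proof}

In the rest of the paper we write $\lambda=\log X$. Call $n$ {\em admissible} for $N$ in each of the following situations:
\begin{itemize}
\item $N$ is even and $n=N_2$;
\item $N\equiv3$ mod $4$ and $n=1$;
\item $N\equiv1$ mod $4$ and $n$ is a prime in $\cP$ dividing $N$.
\end{itemize}

\begin{prop}\label{p:below}
Fix $\eta$ with $0<\eta<1/4$, and let $z=\lambda^{\log2-\eta}$. All but $O(X\lambda^{-\varepsilon})$ positive integers $N\le X$ have the following property: if $n\le z$ is admissible for $N$, then $N$ is realised by triples of at least $z/n$ different types.
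\end{prop}

\begin{proof}
Fix $n\le z$. If $n$ is admissible for $N\le X$, put $M=N/n+1$, so that $M\le Y=2X/n$. Then $M$ is even, and it is divisible by $4$ when $n$ is odd. By Proposition \ref{p:fam}, we obtain a triple realising $N$ from each divisor $d$ of $M$ such that
\begin{equation}\label{e:d} d=nt-1\ \ {\rm with}\ \gcd(t,2n)=1\ ,\qquad {\rm and}\qquad M/d\equiv2\ {\rm mod}\ 6\ . \end{equation}
Different divisors give different types, since $\ell=2(d+1)$.

We look for $d$ in the form $eM_3d'$, where $e=1$ for even $n$ and $e=2$ for odd $n$, and $d'$ is a divisor of $M$ coprime to $6n$. Any such $d$ divides $M$, and $M/d$ is even and coprime to $3$. Suppose that $M_3$ and the class of $M/M_3$ mod $3$ are given. The second condition in (\ref{e:d}) then confines $d'$ to one reduced class mod $3$. The first condition is equivalent to $d\equiv n-1$ mod $2n$ if $n$ is even, and it holds automatically if $n=1$. If $n\in\cP$, it says that $d\equiv-1$ mod $n$ but not mod $n^2$. So (\ref{e:d}) holds whenever $d'$ lies in a certain set $T$, consisting of one reduced class mod $6n$ in the first two cases, and of $n-1$ reduced classes mod $6n^2$ in the third. In each case $T$ has density $\tau=1/(2n)$.

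There are $O(Y/\lambda)$ integers $M\le Y$ with $M_3>\lambda$, and the other $M$ give rise to $O(\log\lambda)$ sets $T$. Apply Lemma \ref{l:erd} to each of these sets, with $\eta/2$ in place of $\eta$, noting that $\log Y\sim\lambda$. For large $X$ we find that all but $O(Y\lambda^{-\varepsilon})$ of our integers $M$ have at least $z/n$ divisors satisfying (\ref{e:d}). Summation over $n\le z$ costs only a factor $O(\log\lambda)$.
\end{proof}

%------------------------------------------------
\section{Divisors in residue classes: Above the threshold}\label{sec:above}

We next show that few integers have a representation, in the sense of section \ref{sec:comp}, with $\rho$ much larger than $\lambda^{\log 2}$. Let $\Omega(m)$ be the number of prime factors of $m$, counted with multiplicity. We use the following case of Shiu's theorem \cite{Shi}: uniformly for $y\ge2$ and $u\le\sqrt y$,
\begin{equation}\label{e:shiu} \sum_{m\le y,\ \ m\equiv-1\ {\rm mod}\ u}2^{-\Omega(m)}\ \ll\ \frac{y}{\varphi(u)\sqrt{\log y}}\ . \end{equation}

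\begin{prop}\label{p:above}
Fix $\theta$ with $0<\theta<1/4$. There is a set $\cE$ of $O(X\lambda^{-\varepsilon})$ integers such that, for every $R\ge1$, the positive integers $N\le X$ outside $\cE$ have altogether $O(X\lambda^{\log2+3\theta}/R)$ representations with $\rho\ge R$.
\end{prop}

\begin{proof}
In a representation of $N\le X$ write $\rho=\rho^\flat\sigma$, where $\sigma$ is squarefull, and $\rho^\flat=uv$, where $u\mid K$ and $v\mid L$. We have $(K-1)(L-1)=N/\rho+1$, and hence $KL\le Y=8X/\rho$. Let $\cE$ consist of those $N\le X$ which have
\begin{itemize}
\item[(i)] a squarefull divisor greater than $\lambda^\theta$, or
\item[(ii)] a representation with $\rho^\flat>\lambda^2$, or
\item[(iii)] a divisor $\rho\le\lambda^3$ with $\Omega(N/\rho+1)>(1+\theta)\log\lambda$.
\end{itemize}
There are $O(X\lambda^{-\theta/2})$ integers of kind (i). For given $u,v,\sigma$ there are $\ll Y\lambda/(uv)$ pairs $(K,L)$, and $\sum1/\sigma$ converges. So the number of integers of kind (ii) is
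\[ \ll\ X\lambda\sum_{uv>\lambda^2}(uv)^{-2}\ \ll\ X\lambda^{-1/2}\ . \]
By the Hardy--Ramanujan estimate for large values of $\Omega$, each $\rho\le\lambda^3$ accounts for $O(X\lambda^{-\varepsilon}/\rho)$ integers of kind (iii). Thus $\cE$ has the stated size.
\smallskip

A representation of an integer outside $\cE$ has $\sigma\le\lambda^\theta$ and $uv\le\lambda^2$. It therefore satisfies
\[ 1\ \le\ \lambda^{\log2+\theta}\,2^{-\Omega(K-1)}\,2^{-\Omega(L-1)}\ . \]
Fix $u,v,\sigma$. We claim that the sum of $2^{-\Omega(K-1)-\Omega(L-1)}$ over all $K,L\ge2$ with $u\mid K$, $v\mid L$ and $KL\le Y$ is $\ll Y/(\varphi(u)\varphi(v))$. By symmetry we may restrict to $L\le\sqrt Y$. By (\ref{e:shiu}), the sum of $2^{-\Omega(K-1)}$ over $K\le Y/L$ is then $\ll Y/(L\varphi(u)\sqrt\lambda)$. Moreover,
\[ \sum_{2\le L\le\sqrt Y,\ \ v\mid L}\frac{2^{-\Omega(L-1)}}L\ \ll\ \frac{1+\log v}v+\frac{\sqrt\lambda}{\varphi(v)}\ \ll\ \frac{\sqrt\lambda}{\varphi(v)}\ , \]
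where the terms with $L\le 2v^2$ are estimated trivially and the rest by (\ref{e:shiu}) and partial summation. This proves the claim.

Since $uv\le\lambda^2$, we have $uv/(\varphi(u)\varphi(v))\ll\lambda^{\theta/2}$, and each value of $\rho^\flat$ has $O(\lambda^{\theta/2})$ factorisations $uv$. If $\rho\ge R$, then $\rho^\flat\ge R\lambda^{-\theta}$. The number of representations in question is therefore
\[ \ll\ X\lambda^{\log2+2\theta}\sum_{\sigma}\frac1\sigma\sum_{m\ge R\lambda^{-\theta}}\frac1{m^2}\ \ll\ \frac{X\lambda^{\log2+3\theta}}R\ . \qedhere \]
\end{proof}

%------------------------------------------------
\section{Enumeration of the gaps}\label{sec:enum}

Let $\cW$ be the set of integers which are congruent to $1$ mod $4$, are not divisible by $9$, and belong to no linear family. Let $\cS(z)$ be the set of positive integers $N\le X$ having no prime factor $p\le z$ in $\cP$. These two sets describe the gaps up to a small error.

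\begin{thm}\label{t:desc}
Fix $\eta$ with $0<\eta<1/4$, and put $z_\pm=\lambda^{\log2\pm\eta}$. For all but $O(X\lambda^{-\varepsilon})$ positive integers $N\le X$ the following hold:
\begin{itemize}
\item[{\rm (a)}] if $N+2$ is a gap, then $N\in\cW\cap\cS(z_-)$;
\item[{\rm (b)}] if $N\in\cW\cap\cS(z_+)$, then $N+2$ is a gap.
\end{itemize}
\end{thm}

\begin{proof}
(a) Discard the exceptions to Proposition \ref{p:below} and the $O(X/z_-)$ integers with $N_2>z_-$. If a remaining $N$ is not realised, then no $n\le z_-$ is admissible for it. Hence $N\equiv1$ mod $4$ and $N\in\cS(z_-)$. By Corollary \ref{c:easy} and Proposition \ref{p:lin}(a), we also have $N\in\cW$.
\smallskip

(b) We count the $N\in\cW\cap\cS(z_+)$ which are realised by some triple. Discard the $O(X/z_+)$ integers divisible by the square of a prime greater than $z_+$. The remaining $N$ satisfy the hypotheses of Proposition \ref{p:obs}.

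If the triple falls under case (I), then by Propositions \ref{p:rep} and \ref{p:obs} there is a representation of $N$ in which $\rho$ has a prime factor in $\cP$. This prime divides $N$, and so $\rho>z_+$. Proposition \ref{p:above}, with $\theta=\eta/4$ and $R=z_+$, shows that there are $O(X\lambda^{-\varepsilon})$ such $N$.

If the triple falls under case (II), then it is reduced, by Proposition \ref{p:lin}(b) and the definition of $\cW$. Its parameters determine $N$ and satisfy $h\le84X$. By Proposition \ref{p:sparse} there are $O(X^{9/10})$ such $N$.
\end{proof}

It remains to count $\cW\cap\cS(z)$. Let ${\cal A}$ be a set of integers with period $Q$, and consider the residue classes $x$ mod $Q$ for which $\gcd(x,Q)$ has no prime factor in $\cP$. Let $\mu({\cal A})$ be the proportion of these classes that lie in ${\cal A}$. By the Chinese remainder theorem this does not depend on the choice of period. The function $\mu$ is finitely additive, and its value on a single class mod $Q$ is at most $1/\varphi(Q)$.

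Define $\cW_w$ in the same way as $\cW$, but excluding only the linear families with $h\le w$. The sets $\cW_w$ are periodic and decrease with $w$, so we may put
\[ \delta=\lim_{w\to\infty}\mu(\cW_w)\ . \]
For a linear family we have $\varphi(A)\gg h^{19/20}$. Proposition \ref{p:sparse} therefore gives
\begin{equation}\label{e:tail} \sum_{h>w}\frac1{\varphi(A)}\ \ll\ w^{-1/20}\ , \end{equation}
the sum being over the parameters of linear families with $h>w$.

\begin{prop}\label{p:pos}
We have $\delta>0$.
\end{prop}

\begin{proof}
Let $w\ge3$, and let ${\cal A}$ be the set of integers congruent to $1$ mod $12$ with no prime factor $p\le w$. Then $\mu({\cal A})\ge\frac1{12}\prod_{p\le w}(1-1/p)\gg1/\log w$.

Suppose that some $x\in{\cal A}$ lies in a linear family with $h\le w$. All prime factors of $12Ah$ are at most $w$, so $x$ is coprime to $12Ah$. By Dirichlet's theorem, the class of $x$ mod $12Ah$ contains a prime $p>13$. This prime is congruent to $1$ mod $12$ and lies in the same linear family, so it is realised. That contradicts the theorem of \cite{BNS} quoted in the Introduction.

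Hence ${\cal A}\subseteq\cW_w$, and (\ref{e:tail}) gives $\delta\ge\mu({\cal A})-O(w^{-1/20})$. This is positive when $w$ is large.
\end{proof}

Put $\Pi(z)=\prod(1-1/p)$, the product being over the primes $p\le z$ in $\cP$. Mertens' theorem for the primes congruent to $3$ mod $4$, see \cite{Wil}, states that
\begin{equation}\label{e:mert} \Pi(z)\sim\frac{C_0}{\sqrt{\log z}}\ ,\qquad {\rm where}\quad C_0=\frac32\bigg(\frac{\pi e^{-\gamma}}2\prod_{p\equiv3\ {\rm mod}\ 4}\Big(1-\frac1{p^2}\Big)\bigg)^{1/2} \end{equation}
and $\gamma$ is Euler's constant. The factor $3/2$ accounts for the omission of the prime $3$ from $\cP$.

\begin{prop}\label{p:sieve}
If $z=\lambda^\alpha$ for a fixed $\alpha$ with $0<\alpha<1$, then $|\cW\cap\cS(z)|\sim\delta X\Pi(z)$.
\end{prop}

\begin{proof}
Consider a class $x$ mod $Q$. If a prime $p\le z$ in $\cP$ divides $\gcd(x,Q)$, the class contains no element of $\cS(z)$. Otherwise, by inclusion and exclusion, it contains
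\[ \frac XQ\prod_{p\in\cP,\ p\le z,\ p\nmid Q}\Big(1-\frac1p\Big)+O(2^z) \]
of them, and $2^z=X^{o(1)}$. For fixed $w$ this gives $|\cW_w\cap\cS(z)|=(\mu(\cW_w)+o(1))X\Pi(z)$.

An element of $\cW_w\setminus\cW$ lies in a linear family with $h>w$. If $h\le\lambda$, the formula above with $Q=A$ shows that the family contains $O(X\Pi(z)/\varphi(A))$ elements of $\cS(z)$. If $h>\lambda$, it contains at most $84X/h$ positive integers up to $X$, by Proposition \ref{p:lin}(a). Using (\ref{e:tail}) and Proposition \ref{p:sparse} we obtain
\[ |(\cW_w\setminus\cW)\cap\cS(z)|\ \ll\ w^{-1/20}X\Pi(z)+X\lambda^{-1/10}\ . \]
The last term is $o(X\Pi(z))$ by (\ref{e:mert}). The result follows on letting first $X$ and then $w$ tend to infinity.
\end{proof}

We can now prove our main result.

\begin{thm}\label{t:main}
The number of $g\le X$ for which the non-orientable surface of genus $g$ carries no regular map is asymptotic to
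\[ \frac{\kappa X}{\sqrt{\log\log X}}\ ,\qquad {\rm where}\quad \kappa=\frac{C_0\,\delta}{\sqrt{\log2}}>0\ . \]
\end{thm}

\begin{proof}
By Theorem \ref{t:desc}, this number lies between $|\cW\cap\cS(z_+)|$ and $|\cW\cap\cS(z_-)|$, up to an error $O(X\lambda^{-\varepsilon})$. By Proposition \ref{p:sieve} and (\ref{e:mert}),
\[ |\cW\cap\cS(z_\pm)|\ \sim\ \frac{C_0\,\delta\,X}{\sqrt{(\log2\pm\eta)\log\log X}}\ . \]
Here $\eta>0$ may be taken arbitrarily small, and $\delta>0$ by Proposition \ref{p:pos}.
\end{proof}

%------------------------------------------------
\section{Enumeration of types on a typical surface}\label{sec:types}

The same estimates show how many kinds of regular maps a typical surface carries. Let $\nu(g)$ be the number of types of regular maps on the non-orientable surface of genus $g$. As usual, `almost all' means all outside a set of density zero.

\begin{thm}\label{t:types}
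Let $\xi>0$. Then $\nu(g)\ge(\log g)^{\log2-\xi}$ for almost all $g$, and $\nu(g)\le(\log g)^{\log2+\xi}$ for almost all odd $g$.
\end{thm}

\begin{proof}
We may assume that $\xi<1/2$, and it suffices to consider $N=g-2$ with $\sqrt X\le N\le X$. Put $\eta=\xi/3$. An integer $N\le X$ with no admissible $n\le\lambda^\eta$ either has $N_2>\lambda^\eta$ or lies in $\cS(\lambda^\eta)$, and there are $o(X)$ such integers. For all but $o(X)$ of the others, Proposition \ref{p:below} gives at least $\lambda^{\log2-2\eta}$ types. This proves the lower bound.

Now let $N$ be odd. The type of a triple in case (I) is determined, up to duality, by its representation. Apply Proposition \ref{p:above} with $\theta=\xi/4$ and $R=1$. The integers $N\le X$ outside $\cE$ have $O(X\lambda^{\log2+3\xi/4})$ such types altogether. In case (II), by Proposition \ref{p:lin}, both $N$ and the type are determined up to duality by the parameters $(h,k_0,\ell_0)$ of a reduced triple and a positive integer $t\le84X/h$. By Proposition \ref{p:sparse} there are $O(X)$ choices in all. Hence only $o(X)$ odd integers $N\le X$ have more than $(\lambda/2)^{\log2+\xi}$ types.
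\end{proof}

%------------------------------------------------
\section{Remarks}\label{sec:rem}

The function $\sqrt{\log\log X}$ stays below $2$ for all $X\le10^{23}$. One should therefore not expect a census of regular maps to reveal that the gaps have density zero.
\smallskip

The constant $\delta$ is where the classification of maps by their automorphism groups enters Theorem \ref{t:main}. It is determined by the regular maps on extensions of groups of odd order by $\PGL(2,q)$, including $\PGL(2,3)\cong S_4$, since these are the only groups in case (II) with a subgroup of index $2$. The twisted groups $M(q^2)$ play no part; as noted in \cite{EHS}, they support no non-orientable regular maps. Each $\mu(\cW_w)$ can be found by a finite computation and the constant in (\ref{e:tail}) is effective, so $\kappa$ is computable in principle. We have not evaluated it.
\smallskip

By Theorem \ref{t:desc}, only $O(X/(\log X)^\varepsilon)$ of the gaps up to $X$ are even. Even gaps do exist, $18$ and $24$ being examples, but our arguments do not decide whether there are infinitely many.

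\end{document}
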